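# The Neumann and oblique derivative problems for Hessian equations without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the oblique derivative problem for $\sigma_2(D^2u)=f$ is classically solvable on every strictly mean convex domain, in every dimension and for every oblique vector field. For $3\le k\le n-2$ we show that even the Neumann problem for $\sigma_k$ can fail to be solvable on a strictly $(k-1)$-convex domain. For every $k$ we give a necessary and sufficient condition for solvability on such domains. It applies to all vector fields making an angle less than $\pi/4$ with the normal, and to all oblique fields when $k=2$ or $k=n$.

## 1. Introduction

Let $2\le k\le n$. For a symmetric matrix, $\sigma_k$ denotes the $k$-th elementary symmetric function of its eigenvalues, and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. A function is *admissible* if its Hessian lies in $\Gamma_k$ at every point of its domain.

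Throughout, $\Omega\subset\mathbb R^n$ is a smooth bounded domain that is *strictly $(k-1)$-convex*: its principal curvatures lie in $\Gamma_{k-1}$. This is the natural class for the Dirichlet problem. For $k=2$ it means positive mean curvature.

Let $\nu$ be the inner unit normal and $\beta$ a smooth vector field on $\partial\Omega$ with $\beta\cdot\nu>0$. Let $f\in C^\infty(\overline\Omega)$ and $\gamma,\varphi\in C^\infty(\partial\Omega)$, with $f>0$ and $\gamma>0$. We consider three problems:

$$\sigma_k(D^2u)=f\ \text{ in }\Omega,\qquad u_\beta=\gamma u+\varphi\ \text{ on }\partial\Omega,\tag{R}$$

$$\sigma_k(D^2u)=f\ \text{ in }\Omega,\qquad u_\beta=\varphi+\ell\ \text{ on }\partial\Omega,\tag{N}$$

$$\sigma_k(D^2u)=e^vf\ \text{ in }\Omega,\qquad u_\beta=\varphi\ \text{ on }\partial\Omega.\tag{T}$$

The constants $\ell$ and $v$ are unknowns. Problem (T) describes the translating solutions of $\partial_tu=\log\sigma_k(D^2u)-\log f$.

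### Previous results

*The Neumann case $\beta=\nu$.* Lions, Trudinger and Urbas [LTU] solved (R) for $k=n$, and Trudinger [T] treated balls. Ma and Qiu [MQ] solved (R) for all $k$ on uniformly convex domains, and Qiu and Xia [QX] solved (N) there. The recent preprint [A2] also concerns uniformly convex domains. These methods extend to almost convex domains; see [LYZ]. Existence on general strictly $(k-1)$-convex domains is stated as an open problem by Chen and Zhang [CZ].

*The oblique case.* The planar Monge–Ampère equation is well understood [W1, U2, JiT]. For $k=n\ge3$ there are singular examples [W1, U2]. Regularity is then known when $\beta$ is $C^1$-close to $\nu$ [U3], under structure conditions on the boundary operator [Li], or under an assumed tangential quadratic bound on the solution [JiT].

Schnürer and Schwetlick [SS] solved (T) for $k=n$ and $\beta$ $C^1$-close to $\nu$, assuming that some strictly convex function satisfies the boundary condition. They also allow $f$ to depend on $Du$.

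For general $k$, the theory of Jiang and Trudinger [JT1, JT2] requires a strictly regular augmenting matrix, a uniformly concave boundary operator, or sufficiently strong monotonicity in $u$. P. Wang [PW] proved a gradient estimate for the oblique problem and stated existence as open.

### New results

In Theorems 1 and 2, a solution is an admissible function in $C^\infty(\overline\Omega)$.

**Theorem 1.** *Let $k=2$. For every strictly mean convex $\Omega\subset\mathbb R^n$, every oblique $\beta$, and all $f,\gamma,\varphi$ as above, problems (R) and (N) have solutions.*

**Theorem 2.** *Assume that $k=2$, or $k=n$, or that the angle between $\beta$ and $\nu$ is everywhere less than $\pi/4$.*

*(a) Problem (R) has a solution if and only if some admissible $u_0\in C^\infty(\overline\Omega)$ satisfies $\sigma_k(D^2u_0)\le f$ in $\Omega$ and $D_\beta u_0=\gamma u_0+\varphi$ on $\partial\Omega$.*

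*(b) Problem (T) has a solution if and only if some admissible $u_0\in C^\infty(\overline\Omega)$ satisfies $D_\beta u_0\ge\varphi$ on $\partial\Omega$.*

The solution of (R) is unique. In (N) and (T) the constant is unique, and $u$ is unique up to an additive constant.

**Theorem 3.** *In each of the following cases there is $\varphi\in C^\infty(\partial\Omega)$ such that*
$$\sigma_k(D^2u)=1\ \text{ in }\Omega,\qquad u_\beta=u+\varphi\ \text{ on }\partial\Omega$$
*has no solution $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ that is admissible in $\Omega$:*

*(a) $3\le k\le n-2$, $\beta=\nu$, and $\Omega$ is a suitable strictly $(k-1)$-convex domain;*

*(b) $3\le k\le n$, $\Omega$ is the unit ball, and $\beta$ is a suitable field, as $C^0$-close to $\nu$ as we wish.*

Thus, among $2\le k\le n$, the oblique problem (R) is solvable for all data exactly when $k=2$. The Ma–Qiu theorem extends to all strictly $(k-1)$-convex domains when $k=2$, and does not extend when $3\le k\le n-2$. Theorems 1 and 2 are new already for $\beta=\nu$ and $k<n$. Theorem 3(b) adapts the known Monge–Ampère examples.

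Two cases are not decided here. We do not know whether the condition in Theorem 2(a) always holds when $\beta=\nu$ and $k=n-1\ge3$. Nor do we know whether the angle restriction can be removed for $3\le k\le n-1$.

### Method

We extend the scheme of [SS], which has two ingredients. The first is their "ice-cream cone estimate": convexity and the boundary condition control the oscillation without any bound on $\sup|u|$. Lemma 3.2 is its counterpart for admissible functions.

The second, which [SS] adapt from [U3], is a strictly convex function $\psi$ with $(\psi-u)_\beta\ge\delta>0$, used as a weight in the second derivative estimate. We show that an admissible $\psi$ with this property replaces convexity of the domain.

To remove the smallness assumption on the derivatives of $\beta-\nu$, we measure the Hessian in a metric for which $\beta$ is normal to the boundary. For $k=2$, the same test function reduces the global estimate to an interior one, and no $\psi$ is needed.

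## 2. Preliminaries

In Sections 2–5, $u\in C^\infty(\overline\Omega)$ is an admissible solution of (R), where we now allow $\gamma\ge0$. We divide the boundary condition by $\beta\cdot\nu$, so that $\beta\cdot\nu=1$, and extend $\beta,\gamma,\varphi$ smoothly to $\overline\Omega$.

Fix $d\in C^\infty(\overline\Omega)$ equal to the distance to $\partial\Omega$ near $\partial\Omega$ and positive in $\Omega$. Constants $c,C>0$ depend only on $n,k,\Omega,\min f$ and the $C^4$ norms of the data, unless stated otherwise. We write $u_{\xi\zeta}=D^2u(\xi,\zeta)$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $D^2u$. Put
$$F^{ij}=\frac{\partial\sigma_k}{\partial u_{ij}},\qquad L=F^{ij}\partial_i\partial_j.$$
Pointwise computations are made in coordinates that diagonalize $D^2u$. Then $(F^{ij})$ is diagonal with entries $F^i=\sigma_{k-1}(\lambda|i)$, where $(\lambda|i)$ omits $\lambda_i$. Set
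$$\mathcal F=\sum F^i,\qquad E=\sum F^i\lambda_i^2.$$

We use the following standard facts [LiT, W2]. The cone $\Gamma_k$ is convex, $\log\sigma_k$ is concave on it, and $F^{ij}A_{ij}>0$ for $A\in\Gamma_k$. Moreover,
$$|\lambda|<\sigma_1(\lambda),\qquad \lambda_k+\dots+\lambda_n>0,\qquad \sigma_{k-2}(\lambda|ij)>0,\tag{2.1}$$
$$0<F^1\le\dots\le F^n,\qquad F^k\ge c\mathcal F,\qquad \mathcal F\ge c\lambda_1\cdots\lambda_{k-1}.\tag{2.2}$$
In particular, $F^i\ge c\mathcal F$ whenever $\lambda_i<0$. The Newton–Maclaurin inequalities and $f\ge c$ give
$$\mathcal F\ge c,\qquad \mathcal F^{k-1}\ge c\lambda_1.\tag{2.3}$$
Finally, $Lu=kf$ and $Lu_i=f_i$.

**Lemma 2.1.** *For every $\varepsilon>0$, $\ \sum F^i|\lambda_i|\le\lambda_1(\varepsilon\mathcal F+C_\varepsilon F^1)$.*

*Proof.* By (2.1), $|\lambda_i|\le n\lambda_k$ for $i\ge k$. Hence
$$\sum F^i|\lambda_i|\le C\lambda_1\cdots\lambda_k\le C\lambda_k\mathcal F.$$
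It therefore suffices to show that $\lambda_k\ge\varepsilon\lambda_1$ implies $F^1\ge c_\varepsilon\lambda_1^{k-1}$. This is clear for $k=n$.

If it fails for $k<n$, compactness gives $\lambda\in\overline\Gamma_k$ with $\lambda_k>0$ and $\sigma_{k-1}(\lambda')=0$, where $\lambda'=(\lambda|1)$. Then $\sigma_k(\lambda')=\sigma_k(\lambda)\ge0$ and $\sigma_{k-2}(\lambda')\ge0$. By Newton's inequality, one of these two numbers is zero.

The real-rooted polynomial $\prod_{i\ge2}(t+\lambda_i)$ thus has two consecutive zero coefficients. By Rolle's theorem all its lower coefficients vanish. So $\lambda'$ has at most $k-2$ nonzero entries, contradicting $\lambda_k>0$. ∎

Call a smooth Riemannian metric $g$ on $\overline\Omega$ *adapted* if $g(\beta,\tau)=0$ for all vectors $\tau$ tangent to $\partial\Omega$. For $H\ge1$, an example is
$$g_H(\xi,\xi)=|\xi-(\xi\cdot Dd)\beta|^2+H^2(\xi\cdot Dd)^2.\tag{2.4}$$
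Once $g$ is chosen, constants may depend on it. All derivatives remain Euclidean.

**Lemma 2.2.** *If the angle between $\beta$ and $\nu$ is everywhere less than $\pi/4$, there are an adapted metric $g$ and $s\in(0,1/\sqrt2)$ such that*
$$g(\xi,\zeta)^2\le s^2g(\xi,\xi)\,g(\zeta,\zeta)\qquad\text{whenever }\xi\cdot\zeta=0.\tag{2.5}$$

*Proof.* Let $b=\beta/|\beta|$, with tangential part $b^T$. Choose $s$ with $\max|b^T|<s<1/\sqrt2$. At a boundary point let $R$ be $|b^T|$ times the reflection taking $b$ to $-b^T/|b^T|$, with $R=0$ if $b^T=0$. Then $R$ is symmetric, its operator norm is less than $s$, and $(I+R)\beta$ is parallel to $\nu$.

The symmetric matrices $g$ with $g\beta\parallel\nu$ form a smooth vector bundle over $\partial\Omega$. The condition $\|g-I\|<s$ is open and convex. A partition of unity therefore gives a smooth section satisfying it. Extend this section to $\overline\Omega$ by interpolating with $I$.

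For Euclidean orthonormal $\xi,\zeta$, let $G$ be their Gram matrix with respect to $g$. Its eigenvalues lie in $[1-s,1+s]$. Hence
$$1-\frac{G_{12}^2}{G_{11}G_{22}}\ge\frac{4\det G}{(\operatorname{tr}G)^2}\ge1-s^2.\qquad∎$$

## 3. Gradient and oscillation estimates

Fix an adapted metric $g$, and set
$$p=Du-(\gamma u+\varphi)Dd,\qquad q=g^{-1}p,\qquad P=p\cdot q.$$
On $\partial\Omega$ we have $g(q,\beta)=p\cdot\beta=0$, so $q$ is tangent.

Let $m=1+\max|u|$ and $R=m+|Du|$. Then $\partial_jp_i=u_{ij}+O(R)$ and $Lp_i=O(R\mathcal F)$. Tangential differentiation of the boundary condition gives $u_{\beta\tau}=O(R)$ for unit tangent vectors $\tau$. With the Cauchy–Schwarz inequality, these facts yield
$$P_j=2\lambda_jq_j+O(R^2),\qquad LP\ge cE-CR^2\mathcal F,\qquad |P_\beta|\le CR^2\ \text{ on }\partial\Omega.\tag{3.1}$$

The next lemma is a Bernstein argument as in [CW, MQ, PW]. We need its linear dependence on $m$.

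**Lemma 3.1.** *$|Du|\le C(1+\max|u|)$.*

*Proof.* Let $h(t)=-\frac18\log(2m-t)$. On the range of $u$, $h'$ is comparable to $1/m$, $h''=8h'^2$, and the oscillation of $h$ is bounded. Consider a maximum point of
$$W=\tfrac12\log P+Kd+h(u).$$
It suffices to bound $R/m$ at this point. If $R/m$ is large, then $P$ is comparable to $R^2$ and $Du\cdot q\ge cR^2$. At a boundary point, (3.1) gives $W_\beta\ge K-C$. Fixing $K$ large, we see that the maximum is interior.

There $DW=0$ gives
$$\lambda_iq_i=-Ph'u_i+O(R^2).$$
Choose $i$ with $u_iq_i\ge cR^2$. Then $|u_i|\ge cR$, and $\lambda_iq_i^2\le-cR^4/m+CR^3<0$. Hence $F^i\ge c\mathcal F$, and
$$0\ge LW\ge-C\mathcal F-2\sum F^j(Kd_j+h'u_j)^2+h''\sum F^ju_j^2\ge-C\mathcal F+4h'^2F^iu_i^2.$$
It follows that $R\le Cm$. ∎

In [SS], a large gradient is propagated along cones to balls of fixed size, and a covering argument finishes the proof. Here a large oscillation spreads to one of finitely many fixed balls, and a harmonic function carries it back to the boundary.

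**Lemma 3.2.** *Let $u\in C^2(\overline\Omega)$ be subharmonic, with $u_\beta\ge-B$ on $\partial\Omega$ and $|Du|\le B(1+\operatorname{osc}u)$. Then $\operatorname{osc}u\le C(\Omega,\beta,B)$.*

*Proof.* Assume $S=\operatorname{osc}u\ge1$, and put $w=(\max u-u)/S$. This function is nonnegative and superharmonic, and its maximum is $1$. Its Lipschitz constant is at most $C(\Omega)B$. Hence there are closed balls $B_1,\dots,B_N\subset\Omega$, depending only on $\Omega$ and $B$, such that $w\ge\frac12$ on at least one $B_i$.

Let $H_i$ be harmonic in $\Omega\setminus B_i$, equal to $1$ on $\partial B_i$ and to $0$ on $\partial\Omega$. Hopf's lemma gives $D_\beta H_i\ge c$ on $\partial\Omega$. We have $w\ge H_i/2$, with equality at a boundary point $x_0$ where $u$ is maximal. Thus $B/S\ge w_\beta(x_0)\ge c/2$. ∎

**Corollary 3.3.** *If $\gamma\equiv0$, then $|Du|\le C$, independently of $\max|u|$.*

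*Proof.* Normalize $\min u=0$ and combine the two lemmas. ∎

## 4. A test function for second derivatives

In Sections 4 and 5, constants may also depend on $\|u\|_{C^1}$. Put
$$M=1+\max_{\overline\Omega}|D^2u|,\qquad G=\beta\cdot Du-\gamma u-\varphi.$$
Estimates of the following type appear in [JT1].

**Lemma 4.1.** *For every $\varepsilon>0$, $\ u_{\beta\beta}\le\varepsilon M+C_\varepsilon$ on $\partial\Omega$.*

*Proof.* Strict $(k-1)$-convexity gives $\theta,N_0>0$ such that
$$-D^2d+N_0\,Dd\otimes Dd-2\theta I\in\Gamma_k$$
near $\partial\Omega$. Hence, for all large $N$, the function $b=d-Nd^2$ satisfies
$$Lb\le-\theta\mathcal F-NF^{ij}d_id_j\le-\theta\mathcal F-NF^1\qquad\text{on }\{d\le1/(4N)\}.$$
By Lemma 2.1,
$$LG\ge-C\sum F^i|\lambda_i|-C\mathcal F\ge-(\theta\varepsilon M+C)\mathcal F-C_\varepsilon MF^1.$$
Fix a large $N\ge C_\varepsilon/\varepsilon$, and then a large $C'$. The function $G-(\varepsilon M+C')b$ is an $L$-subsolution in the collar. It vanishes on $\partial\Omega$ and is negative on $\{d=1/(4N)\}$, so it is nonpositive.

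Therefore $G_\beta\le\varepsilon M+C'$ on $\partial\Omega$. Since $G_\beta=u_{\beta\beta}+O(1)$, the lemma follows. ∎

Following [LTU], we remove the mixed derivatives. Define
$$\omega_i=u_l\,\partial_i\beta^l-\partial_i(\gamma u+\varphi),\qquad \chi=\omega\otimes Dd+Dd\otimes\omega,\qquad U=D^2u+\chi.$$
For tangent $\tau$ we have $0=G_\tau=u_{\beta\tau}+\omega\cdot\tau$. Thus, on $\partial\Omega$,
$$U(\beta,\tau)=0,\qquad U(\tau,\tau)=u_{\tau\tau}.\tag{4.1}$$
For an adapted metric $g$, let
$$\Lambda(x)=\max\{U_x(\xi,\xi):g_x(\xi,\xi)=1\}.$$
The tensor $\chi$ is affine in $(u,Du)$, with smooth coefficients. By (2.1), $\max(\Lambda,1)$ is comparable to $1+|D^2u|$. Wherever $\Lambda\ge1$,
$$|\chi|\le C,\qquad |D\chi|\le C\Lambda,\qquad |L\chi|\le C\Lambda\mathcal F.\tag{4.2}$$

In the next two lemmas $\Phi$ is any smooth function, and the constants do not depend on $\Phi$.

**Lemma 4.2.** *There is $C_0$ with the following property. Suppose that $\Lambda e^\Phi$ has a local maximum, relative to $\overline\Omega$, at $x_0\in\partial\Omega$, and that $\Phi_\beta(x_0)>C_0$. Then $\Lambda(x_0)\le\varepsilon M+C_\varepsilon$ for every $\varepsilon>0$.*

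*Proof.* Assume $\Lambda(x_0)\ge1$. Both $U$ and $g$ are block diagonal for the splitting $T_{x_0}\partial\Omega\oplus\mathbb R\beta$. So $\Lambda(x_0)$ is attained in the direction $\beta$ or at a tangent vector $\tau$. In the first case, apply Lemma 4.1.

In the second case, regard $\tau$ as a constant vector. Since $G=0$ on $\partial\Omega$, we have $|G_{\tau\tau}|\le C|DG|\le C\Lambda$ at $x_0$. Hence $|u_{\tau\tau\beta}|\le C\Lambda$. The function
$$\log U(\tau,\tau)-\log g(\tau,\tau)+\Phi$$
has a local maximum at $x_0$, so its $\beta$-derivative is nonpositive. By (4.2), $\Phi_\beta(x_0)\le C$. Taking $C_0$ to be this constant excludes the second case. ∎

Now suppose that $\Lambda e^\Phi$ has an interior local maximum at $x_0$, with $\Lambda(x_0)\ge1$. Define
$$S=U-\Lambda(x_0)\,e^{\Phi(x_0)-\Phi}g.$$
Then $S\le0$ near $x_0$. Choose $\xi$ with $g(\xi,\xi)=1$ and $S\xi=0$ at $x_0$. At $x_0$, put
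$$Z=-D\Phi,\qquad Y_{ij}=u_{ijl}\xi^l,\qquad S_j=\partial_jS,\qquad Q=\frac{f_\xi^2}{f}-D^2\sigma_k(Y,Y).$$
Here
$$D^2\sigma_k(Y,Y)=\sum_{i\ne j}\sigma_{k-2}(\lambda|ij)(Y_{ii}Y_{jj}-Y_{ij}^2),\qquad f_\xi=\sum F^iY_{ii}.$$
Concavity of $\log\sigma_k$ in the diagonal directions, and direct computation for $k=n$, give
$$Q\ge\sum_{i\ne j}\sigma_{k-2}(\lambda|ij)Y_{ij}^2\ge0,\qquad Q=\sum_{i,j}\frac{F^j}{\lambda_i}Y_{ij}^2\ \text{ if }k=n.\tag{4.3}$$

**Lemma 4.3.** *At $x_0$, for every vector $\zeta$ and all real $s_1,\dots,s_n$,*
$$S_j(\xi,\xi)=0,\qquad S_j(\xi,\zeta)=Y(e_j,\zeta)-\Lambda Z_j\,g(\xi,\zeta)+O(\Lambda|\zeta|),\tag{4.4}$$
$$L\Phi+\frac Q\Lambda+\frac1\Lambda\sum_jF^j\big[4s_jS_j(\xi,\zeta)+2s_j^2S(\zeta,\zeta)\big]\le\sum_jF^j\big(Z_j^2+C|Z_j|+C\big).\tag{4.5}$$

*Proof.* The function
$$t\mapsto S_{x_0+te_j}(\xi+ts_j\zeta,\ \xi+ts_j\zeta)$$
has a local maximum at $t=0$. Since $S\xi=0$, this gives $S_j(\xi,\xi)=0$ and
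$$S_{jj}(\xi,\xi)+4s_jS_j(\xi,\zeta)+2s_j^2S(\zeta,\zeta)\le0.$$
The second formula in (4.4) follows from the definition of $S$ and (4.2). In the same way,
$$LS(\xi,\xi)\ge Lu_{\xi\xi}+\Lambda L\Phi-\Lambda\sum F^j\big(Z_j^2+C|Z_j|+C\big).$$
Differentiating the equation twice gives $Lu_{\xi\xi}\ge Q-C$. These inequalities together prove (4.5). ∎

## 5. Second derivative estimates

### 5.1. General $k$

**Proposition 5.1.** *Assume that $k=n$, or that the angle between $\beta$ and $\nu$ is everywhere less than $\pi/4$. Suppose that $\psi\in C^\infty(\overline\Omega)$ and $\delta>0$ satisfy*
$$D^2\psi-\delta I\in\Gamma_k\ \text{ in }\overline\Omega,\qquad (\psi-u)_\beta\ge\delta\ \text{ on }\partial\Omega.$$
*Then $M\le C$, where $C$ also depends on $\delta$, on $\|\psi\|_{C^1}$, and, if $k<n$, on the maximal angle.*

*Proof.* Use $g=g_1$ if $k=n$, and the metric of Lemma 2.2 otherwise. Let
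$$\Phi=K(\psi-u)+\eta P,\qquad 0<\eta\le1\le K.$$
Below, $C$ and $O(1)$ are independent of $K$, while $C_K$ may depend on $K$. Let $x_0$ maximize $\Lambda e^\Phi$ over $\overline\Omega$. Then
$$M\le C_K\max(\Lambda(x_0),1).\tag{5.1}$$
For large $K$, (3.1) gives $\Phi_\beta\ge K\delta-C>C_0$ on $\partial\Omega$. If $x_0\in\partial\Omega$, then Lemma 4.2 with $\varepsilon$ small and (5.1) bound $M$.

So let $x_0$ be interior. We may assume that $\Lambda=\Lambda(x_0)$ is large in terms of $K$. We write $o(1)$ for quantities that tend to zero uniformly as $\Lambda\to\infty$ with $K$ fixed.

*Step 1: reduction to bounded eigenvalues.* By (3.1),
$$L\Phi\ge(K\delta-C)\mathcal F-CK+c\eta E,\qquad Z_j^2+C|Z_j|+C\le C_1(K^2+\eta^2\lambda_j^2).$$
Fix $\eta$ so that $C_1\eta^2\le c\eta/2$. Taking all $s_j=0$ in (4.5) gives
$$E\le CK^2\mathcal F.\tag{5.2}$$
Let $J=\{j:F^j>K^{-2}\mathcal F\}$. By (5.2), $|\lambda_j|+|Z_j|\le C_K$ for $j\in J$. By (5.2) and (2.2), also $\lambda_n\ge-C_K$.

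We take $s_j=0$ for $j\notin J$. The terms on the right of (4.5) with $j\notin J$ sum to at most $C\mathcal F+c\eta E/2$. Thus
$$(K\delta-C)\mathcal F-CK+\mathcal T\le\sum_{j\in J}F^j\big(Z_j^2+C|Z_j|\big),\tag{5.3}$$
where
$$\mathcal T=\frac Q\Lambda+\frac1\Lambda\sum_{j\in J}F^j\big[4s_jS_j(\xi,\zeta)+2s_j^2S(\zeta,\zeta)\big].$$

*Step 2: splitting $\xi$.* Let $B=\{i:\lambda_i>\sqrt\Lambda\}$, which is disjoint from $J$. Write $\xi=\xi'+\zeta$ with $\xi'=\sum_{i\in B}\xi_ie_i$. This fixes $\zeta$. Since $|U\zeta|\le C_K\sqrt\Lambda$ and $U\xi=\Lambda g\xi$, we have
$$g(\xi,\zeta)=o(1),\qquad -\frac{S(\zeta,\zeta)}\Lambda=g(\zeta,\zeta)+o(1),\qquad \sum_{i\in B}\lambda_i\xi_i^2=(1+o(1))\Lambda.\tag{5.4}$$

For $i\in B$ and $j\in J$, (5.2) gives $F^i=o(1)F^j$. Consequently
$$\sigma_{k-2}(\lambda|ij)=\frac{F^j-F^i}{\lambda_i-\lambda_j}=(1+o(1))\frac{F^j}{\lambda_i}.$$
Put $a_j=Y(e_j,\xi')/\Lambda$. By (5.4) and Cauchy–Schwarz, the pairs in $B\times J$ and $J\times B$ contribute to $Q/\Lambda$, through (4.3), at least
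$$(2-o(1))\sum_{j\in J}F^ja_j^2.\tag{5.5}$$

*Step 3: the component $\zeta$.* We claim that there is $t_0\in(0,1)$, independent of $K$, such that for suitable $s_j$ and $b_j$,
$$Z_j=a_j+b_j+O(1)\quad(j\in J),\qquad \mathcal T\ge\sum_{j\in J}F^j\Big[(2-o(1))a_j^2+\frac2{t_0}b_j^2\Big].\tag{5.6}$$

First suppose that $g$ is the metric of Lemma 2.2. Put $t=g(\zeta,\zeta)$. By (5.4),
$$g(\xi',\zeta)=-t+o(1),\qquad g(\xi',\xi')=1+t+o(1).$$
Since $\xi'\cdot\zeta=0$, (2.5) gives $t^2\le s^2t(1+t)+o(1)$. Hence $t\le s^2/(1-s^2)+o(1)$.

Because $s^2<\frac12$, we can fix $t_0$ with $s^2/(1-s^2)<t_0<1$. Then $S(\zeta,\zeta)\ge-t_0\Lambda$. Choose
$$b_j=S_j(\xi,\zeta)/\Lambda,\qquad s_j=b_j/t_0.$$
The bracket in $\mathcal T$ is at least $2\Lambda b_j^2/t_0$. By (4.4) and (5.4),
$$b_j=Y(e_j,\zeta)/\Lambda+O(1),\qquad Z_j=Y(e_j,\xi)/\Lambda+O(1).$$
With (5.5), this proves (5.6).

If $k=n$, take $s_j=0$ and $b_j=Y(e_j,\zeta)/\Lambda$. The pairs $(i,j)$ with $i\notin B$ and $j\in J$ were not used in (5.5). By the second formula in (4.3), they contribute to $Q/\Lambda$ at least
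$$\Lambda^{-3/2}\sum_{j\in J}F^j\sum_{i\notin B}Y_{ij}^2\ge c\sqrt\Lambda\sum_{j\in J}F^jb_j^2.$$
So (5.6) holds with $t_0=\frac12$.

*Step 4: conclusion.* The bracket in (5.6) is at least
$$\Big(\frac2{1+t_0}-o(1)\Big)(a_j+b_j)^2.$$
Since $2/(1+t_0)>1$, this is at least $Z_j^2+C|Z_j|-C'$, with $C'$ independent of $K$. Now (5.3) becomes $(K\delta-C)\mathcal F\le CK$.

Fix $K$ large. Then $\mathcal F\le C$ at $x_0$, so $\Lambda(x_0)$ is bounded by (2.3). Finally, (5.1) bounds $M$. ∎

### 5.2. The case $k=2$

We need the following interior estimate.

**Theorem I.** *Let $u\in C^\infty(\overline B_1)$ be admissible with $\sigma_2(D^2u)=f$. If $\|u\|_{C^1}+\|f\|_{C^2}+\|1/f\|_\infty\le K$, then $|D^2u(0)|\le C(n,K)$.*

This theorem is not new: see Li and Wu [LW] for $f=1$ and [A1] for variable $f$. Since these are recent preprints, the Appendix gives a short proof from published results.

**Proposition 5.2.** *If $k=2$, then $M\le C$ for every oblique $\beta$.*

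*Proof.* We may assume throughout that $M$ is large.

*Step 1: a tangential second derivative is comparable to $M$.* By concavity, $L\Delta u\ge-C$, while $L|x|^2=2\mathcal F\ge c$. With (2.1), the maximum principle gives $M\le C+\max_{\partial\Omega}\Delta u$.

Let $M_T$ be the maximum of the positive part of $u_{\tau\tau}$ over unit tangent vectors $\tau$. Write $\nu=\beta-\beta^T$, where $\beta^T$ is tangent. Lemma 4.1 and the bound on $u_{\beta\tau}$ give
$$\Delta u\le CM_T+\tfrac12M+C\qquad\text{on }\partial\Omega.$$
Hence $M_T\ge3c_1M$ for some constant $c_1>0$.

Use the metric $g_H$ of (2.4). By (4.1), $\max_{\partial\Omega}\Lambda\ge3c_1M$ for every $H\ge1$.

*Step 2: ellipticity in the normal direction.* Consider a point near $\partial\Omega$ with $\Lambda\ge c_1M$, and write $\nu=Dd$ there. A maximizing $g_H$-unit vector $\xi$ satisfies $|\xi\cdot\nu|\le1/H$ and $|\xi|\le C$, with $C$ independent of $H$. Its projection $\hat\xi$ to $\nu^\perp$ therefore satisfies
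$$u_{\hat\xi\hat\xi}\ge c_1M-C-CM/H.$$
Fix $H$ large. Then the restriction $A'$ of $D^2u$ to $\nu^\perp$ has $|A'|\ge cM$. By (2.1),
$$|A'|^2\le(\Delta u)^2-u_{\nu\nu}^2\le2\Delta u\,(\Delta u-u_{\nu\nu}).$$
Since $F^{ij}=\Delta u\,\delta_{ij}-u_{ij}$, we conclude that at such a point
$$F^{ij}d_id_j\ge cM\ge c'\mathcal F.\tag{5.7}$$

*Step 3: the maximum leaves the collar.* Let $\Phi=(C_0+1)d+Nd^2$ on $\{d\le d_0\}$. Here $d_0=d_0(N)$ is so small that $d$ is the distance function there, $2Nd_0\le1$, and $\Phi\le1$. Then $|D\Phi|\le C_0+2$.

Let $x_0$ maximize $\Lambda e^\Phi$ on this closed collar. By Step 1, $\Lambda(x_0)\ge c_1M$. If $0<d(x_0)<d_0$, then (5.7) and (4.5) with $s_j=0$ give
$$(2Nc'-C)\mathcal F\le L\Phi\le C\mathcal F,$$
with $C$ independent of $N$. We fix $N$ so large that this is impossible.

If $d(x_0)=0$, Lemma 4.2 with $\varepsilon=c_1/2$ bounds $M$. If $d(x_0)=d_0$, Theorem I, rescaled to $B_{d_0}(x_0)$, bounds $\Lambda(x_0)$ and hence $M$. ∎

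## 6. Proofs of Theorems 1 and 2

We use the continuity method. In (N) and (T) we normalize $u$ to vanish at a fixed point.

*Uniqueness.* The difference of two admissible solutions satisfies a linear elliptic equation, because $\Gamma_k$ is convex. The maximum principle and Hopf's lemma give the uniqueness statements.

*Openness.* The map $h\mapsto(Lh,\ h_\beta-\gamma h)$ from $C^{2,\alpha}(\overline\Omega)$ to $C^\alpha(\overline\Omega)\times C^{1,\alpha}(\partial\Omega)$ is invertible for $\gamma>0$ [GT, Theorem 6.31].

For $\gamma=0$ it therefore has index zero, and its kernel consists of the constants. By the maximum principle and Hopf's lemma, its range contains neither $(0,1)$ nor any pair $(f,0)$ with $f>0$. So the linearizations of the normalized problems (N) and (T), including the unknown constant, are invertible.

*Closedness.* Given a $C^2$ bound and a positive lower bound for the right-hand side, the equation for $\sigma_k^{1/k}$ is concave and uniformly elliptic. The global $C^{2,\alpha}$ estimate for such equations with oblique boundary conditions [LT], followed by Schauder theory, bounds all derivatives.

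It remains to choose paths of problems, indexed by $t\in[0,1]$, and to bound $\|u\|_{C^2}$ and the unknown constants along them. Each path starts at an admissible function $u_0$, with $\ell=0$ or $v=0$, and uses
$$f_t=(1-t)\sigma_k(D^2u_0)+tf.$$

*Zeroth-order bounds for (R) and (N).* The subharmonic function $u$ attains its maximum at a boundary point, where $u_\beta\le0$. Choose $A$ with $\sigma_k(2AI)>\max_{x,t} f_t$. Then $u-A|x|^2$ attains its minimum at a boundary point, where $u_\beta\ge-C$.

For (R), these two inequalities bound $\max|u|$, and Lemma 3.1 bounds $Du$. For (N), they bound $\ell$, and Corollary 3.3 bounds $\|u\|_{C^1}$.

**Proof of Theorem 1.** Take $u_0=|x|^2$ and
$$\varphi_t=(1-t)(D_\beta u_0-\gamma u_0)+t\varphi,$$
with $\gamma=0$ for (N). The preceding bounds and Proposition 5.2 give a uniform $C^2$ bound. ∎

**Proof of Theorem 2.** Both conditions are necessary, since a solution can serve as $u_0$. For sufficiency, fix $\varepsilon>0$ so small that $\psi=u_0+\varepsilon d$ is admissible on $\overline\Omega$.

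(a) Keep the boundary condition fixed along the path. Since $f_t\ge\sigma_k(D^2u_0)$, the function $u-u_0$ attains its maximum on the boundary. At that point
$$0\ge(u-u_0)_\beta=\gamma(u-u_0).$$
Thus $u\le u_0$ in $\overline\Omega$. On all of $\partial\Omega$ it follows that
$$(\psi-u)_\beta=\gamma(u_0-u)+\varepsilon\,\beta\cdot\nu\ge\varepsilon\,\beta\cdot\nu.$$
Proposition 5.1, or Proposition 5.2 if $k=2$, gives the $C^2$ bound.

(b) Take $\varphi_t=(1-t)D_\beta u_0+t\varphi\le D_\beta u_0$. Again $(\psi-u)_\beta\ge\varepsilon\,\beta\cdot\nu$. So $\psi-u$ has an interior maximum. There $D^2u\ge D^2\psi$, and $e^vf_t\ge\sigma_k(D^2\psi)$. This bounds $v$ from below.

For a large fixed $A$, the function $u+Ad$ has positive $\beta$-derivative on $\partial\Omega$. It therefore has an interior maximum, where $D^2u\le CI$. This bounds $v$ from above.

Corollary 3.3 now bounds $\|u\|_{C^1}$, and Proposition 5.1 or 5.2 bounds $D^2u$. ∎

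## 7. Proof of Theorem 3

We use a singular function of Pogorelov–Urbas type [U1] as a subsolution. Write
$$x=(x',y,z)\in\mathbb R^2\times\mathbb R^{k-3}\times\mathbb R^{n-k+1},\qquad r=|x'|,\qquad \Pi=\{x'=0,\ y=0\},$$
and set
$$h=1+\varepsilon|z|^2,\qquad w_0=r^{4/3}h,\qquad w=w_0+|y|^2.$$
The function $w$ is $C^1$.

Suppose $r>0$ and $\varepsilon|z|^2\le1/16$. The radial and angular entries of $D^2w_0$ are $\frac49r^{-2/3}h$ and $\frac43r^{-2/3}h$. The Schur complement of the $x'$-block in the $z$ variables is
$$2\varepsilon r^{4/3}\Big(I-\frac{8\varepsilon}{h}\,z\otimes z\Big)\ge\varepsilon r^{4/3}I.$$
So $D^2w$ is positive definite. Its principal minor in the $k$ variables $(x',y,z_1)$ gives
$$\sigma_k(D^2w)\ge\tfrac{16}{27}\varepsilon>\varepsilon/2.\tag{7.1}$$

**Lemma 7.1.** *Suppose that $0\in\Omega$, that $\varepsilon|z|^2\le1/16$ on $\Omega$, and that $\beta$ is tangent to $\Pi$ along $\Pi\cap\partial\Omega$. Suppose also that, for a constant $\gamma>0$,*
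$$D_\beta w_0\ge\gamma w_0\quad\text{at all points of }\partial\Omega\text{ with }r\text{ small}.\tag{7.2}$$
*Then there is a smooth $\varphi$ for which the problem $\sigma_k(D^2u)=\varepsilon/2$, $u_\beta=\gamma u+\varphi$ has no solution in $C^2(\Omega)\cap C^1(\overline\Omega)$ that is admissible in $\Omega$.*

*Proof.* Let $\varphi=D_\beta|y|^2-\gamma|y|^2-Kr^2$. This function is smooth and vanishes on $\Pi$. By (7.2), $w_\beta\ge\gamma w+\varphi$ on all of $\partial\Omega$ if $K$ is large.

Suppose $u$ is a solution. The function $w-u$ has no interior maximum with $r>0$, by (7.1). It has none with $r=0$, because the term $r^{4/3}$ prevents a $C^2$ function from touching $w$ from above there. At a boundary maximum,
$$0\ge(w-u)_\beta\ge\gamma(w-u).$$
Hence $u\ge w$. In particular, $u\ge0$ on $\Pi\cap\Omega$.

By (2.1), $\Delta_zu\ge\lambda_k+\dots+\lambda_n>0$. So the maximum of $u$ over $\Pi\cap\overline\Omega$ is attained on $\partial\Omega$. There $\beta$ points into $\Pi\cap\Omega$, and thus $0\ge u_\beta=\gamma u$. It follows that $u\equiv0$ on $\Pi\cap\Omega$, contradicting $\Delta_zu>0$. ∎

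**Proof of (a).** Let $\Omega=\{\Theta<0\}$, where
$$\Theta=|y|^2+|z|^2+(\delta^2r^2-1)^2-2.$$
The critical values of $\Theta$ are $-1$ and $-2$, so $\partial\Omega$ is smooth. The set $\Omega$ is bounded and connected, since it is fibred by balls over a disc.

On $\overline\Omega$ we have $D^2\Theta=\operatorname{diag}(0,0,2I_{n-2})+O(\delta^2)$. Since $k\le n-2$, this lies in $\Gamma_k$ for small $\delta$. The restriction of a matrix in $\Gamma_k$ to a hyperplane lies in $\Gamma_{k-1}$, so $\Omega$ is strictly $(k-1)$-convex.

The normal $\nu=-D\Theta/|D\Theta|$ is tangent to $\Pi$ along $\Pi\cap\partial\Omega$, and
$$D_\nu w_0=\frac{r^{4/3}}{|D\Theta|}\Big[\tfrac{16}3\delta^2(1-\delta^2r^2)h-4\varepsilon|z|^2\Big].$$
At boundary points with $r=0$ we have $|D\Theta|=2$ and $|z|\le1$. Also $|z|^2\le2$ on $\Omega$. So the hypotheses of Lemma 7.1 hold with $\varepsilon=\min(\delta^2/2,\,1/32)$ and $\gamma=\delta^2$.

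Dilating $\Omega$ by the factor $\gamma$ makes the Robin coefficient $1$. Multiplying $u$ and $\varphi$ by a constant makes the right-hand side $1$. ∎

**Proof of (b).** On the unit sphere take
$$\beta=-x+3\vartheta(r)\,(x',0,0),$$
where the smooth cutoff $0\le\vartheta\le1$ equals $1$ near $0$ and vanishes for $r\ge r_0$. Then $|\beta-\nu|\le3r_0$, so $\beta$ is oblique and close to $\nu$ for small $r_0$. It is tangent to $\Pi$ along $\Pi\cap\partial\Omega$.

For $\varepsilon=1/16$ and small $r$,
$$D_\beta w_0=r^{4/3}\big(\tfrac83h-2\varepsilon|z|^2\big)\ge w_0.$$
Apply Lemma 7.1 with $\gamma=1$, and multiply $u$ and $\varphi$ by a constant. ∎

## Appendix. Proof of Theorem I

We use two published results.

- **The Pogorelov estimate of Chou and Wang [CW].** Let $u,w$ be smooth and admissible on the closure of a domain $D\subset B_1$, with $\sigma_2(D^2u)=f$, $w>u$ in $D$, and $w=u$ on $\partial D$. Then $(w-u)^b|D^2u|\le C$ in $D$. The constants $b,C$ depend only on $n$, $\|f\|_{C^2}$, $\min f$ and the $C^1$ norms of $u$ and $w$.
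- **The theorem of De Philippis and Rindler [DR, Theorem 1.1], for the operator $\operatorname{div}\operatorname{div}$.** Let $m$ be a symmetric-matrix-valued Radon measure on an open set, with $\partial_i\partial_jm^{ij}=0$. At almost every point for the singular part of $|m|$, the polar $a=dm/d|m|$ satisfies $a(e,e)=0$ for some $e\ne0$.

The reduction to [CW] through strict 2-convexity follows Mooney [M].

Suppose Theorem I fails. Then there are functions $u_j$ satisfying its hypotheses on $B=B_1$, with $|D^2u_j(0)|\to\infty$ and $u_j\to u$ uniformly. By the divergence theorem,
$$\int_B\Delta u_j\le C.\tag{A.1}$$

No admissible $w\in C^\infty(\overline B)$ can satisfy $w-w(0)<u-u(0)$ on $\partial B$. Otherwise, after adding a constant, $w(0)>u(0)$ and $w<u$ on $\partial B$. The Pogorelov estimate, on the component of $\{w>u_j\}$ containing $0$, would then bound $D^2u_j(0)$.

*Step 1: duality.* In $C(\overline B;\mathrm{Sym}_n)\times C(\partial B)$, the open convex set
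$$\{(A,h):A(x)\in\Gamma_2\text{ for all }x,\ \ h<u-u(0)\}$$
is therefore disjoint from the subspace of pairs $(D^2w,\ w-w(0))$ with $w\in C^\infty(\overline B)$. By the Hahn–Banach theorem, some nonzero functional $\int A\cdot dm-\int h\,d\mu$ vanishes on the subspace and is positive on the open set.

Positivity implies $\mu\ge0$ and $\int(u-u(0))\,d\mu\le0$. It also implies $m=a\rho$, where $\rho\ge0$ is a scalar measure, $\operatorname{tr}a=1$, and $a\cdot A\ge0$ for all $A\in\Gamma_2$. In particular $a\ge0$. With $\mathcal L=a^{ij}\partial_i\partial_j$, we have
$$\int\mathcal Lw\,d\rho=\int(w-w(0))\,d\mu\qquad\text{for all }w\in C^\infty(\overline B).\tag{A.2}$$

If $\mu=0$, the choice $w=|x|^2$ gives $\rho=0$. So $\mu\ne0$. Choosing $w$ equal to $0$ near the origin and to $1$ near $\partial B$ shows that $\rho(O)>0$, where $O=B\setminus\{0\}$. Also $\partial_i\partial_jm^{ij}=0$ in $O$. Taking $w=u_j$ gives
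$$0<\varepsilon_j:=\int\mathcal Lu_j\,d\rho\longrightarrow0.$$

*Step 2: the structure of $a$.* Let $A^\circ$ denote the trace-free part of $A$. Then $\Gamma_2$ is the round cone $|A^\circ|<\sqrt{(n-1)/n}\,\operatorname{tr}A$. Hence $|a^\circ|^2\le1/(n(n-1))$, that is, $|a|^2\le1/(n-1)$. For $A\in\Gamma_2$,
$$a\cdot A\ge\frac1n\Big(\operatorname{tr}A-\sqrt{\tfrac n{n-1}}\,|A^\circ|\Big)\ge\frac{\sigma_2(A)}{(n-1)\operatorname{tr}A}.\tag{A.3}$$
Thus $\int(\Delta u_j)^{-1}d\rho\to0$. If $\rho_0$ is the density of the absolutely continuous part of $\rho$, then (A.1) gives
$$\Big(\int_B\sqrt{\rho_0}\Big)^2\le\int_B\frac{\rho_0}{\Delta u_j}\int_B\Delta u_j\longrightarrow0.$$
So $\rho$ is singular. By [DR], $a$ has rank at most $n-1$ at $\rho$-almost every point of $O$. Together with $\operatorname{tr}a=1$ and $|a|^2\le1/(n-1)$, this forces
$$a=\frac{I-e\otimes e}{n-1},\qquad |e|=1,\qquad \rho\text{-a.e. in }O.\tag{A.4}$$

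*Step 3: a density bound.* Choose $\zeta\in C_c^\infty(O)$ with $\int\zeta^2d\rho=1$. Let $2r_0$ be the distance from its support to $\partial O$. Take $r<r_0$ and $z\in O$ with $\operatorname{dist}(z,\partial O)\ge r_0$. Let $w$ be radial about $z$, with
$$Dw=(1+s^2)^{-(n-1)/2}(x-z),\qquad s=|x-z|/r.$$
By (A.4), $\mathcal Lw\ge(1+s^2)^{-(n+1)/2}$ at $\rho$-almost every point of $O$. On $\partial O=\partial B\cup\{0\}$, both $|D^2w|$ and $|w-w(0)|$ are at most $Cr^{n-1}$. So (A.2) gives
$$\rho(B_r(z))\le Cr^{n-1}.\tag{A.5}$$

*Step 4: translations.* Let $\varepsilon_j\le r<r_0$ and $|y|\le r$. Near the support of $\zeta$, put
$$h=u_j(\cdot+y)-u_j+Kr.$$
Then $0\le h\le2Kr$ and $\mathcal Lh\ge-\mathcal Lu_j$. By (A.2),
$$0=\int\mathcal L(\zeta^2h^2)\,d\rho=\int\Big[2\zeta^2h\,\mathcal Lh+2\zeta^2a(Dh,Dh)+8\zeta h\,a(D\zeta,Dh)+h^2\mathcal L(\zeta^2)\Big]d\rho.$$
Cauchy–Schwarz gives $\int\zeta^2a(Dh,Dh)\,d\rho\le Cr^2$. Expanding $\int\mathcal L(\zeta^2h)\,d\rho=0$ then gives $\int\zeta^2\mathcal Lh\,d\rho\le Cr$. By (A.3) and $\varepsilon_j\le r$,
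$$\int\frac{\zeta^2(x)}{\Delta u_j(x+y)}\,d\rho(x)\le C_1r.$$

Average this inequality over $y\in B_r$. The function
$$\theta_r(z)=|B_r|^{-1}\int_{B_r(z)}\zeta^2\,d\rho$$
is a probability density on $B$ with $\int\theta_r/\Delta u_j\le C_1r$. By (A.5), $\theta_r\le C/r$.

By Chebyshev's inequality, the set $\{\Delta u_j>1/(2C_1r)\}$ has $\theta_r$-mass at least $\frac12$. Its Lebesgue measure is therefore at least $cr$. This holds for all $r\in[\varepsilon_j,r_0)$, so
$$\int_B\Delta u_j=\int_0^\infty|\{\Delta u_j>t\}|\,dt\ge c\log\frac{r_0}{\varepsilon_j}\longrightarrow\infty.$$
This contradicts (A.1). ∎
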